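# Affine group schemes that are not linear, and a question of Totaro

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every regular Noetherian ring of dimension at least 3 we construct a smooth affine group scheme with connected fibres that has no faithful representation. The theorem of Raynaud, Thomason and Gabber in dimension at most 2 is therefore optimal. The same method gives, over every field, a smooth algebraic stack with affine diagonal that fails the resolution property, answering a question of Totaro. In the other direction, we prove that the resolution property lifts along nilpotent thickenings when a prime is nilpotent. Hence every flat affine group scheme of finite type over an Artinian local ring of positive residue characteristic is linear, which answers Conrad's question in characteristic $p$.

## Introduction

A group scheme over a ring $A$ is *linear* if it is a closed subgroup scheme of some $\mathrm{GL}_{n,A}$. A Noetherian algebraic stack has the *resolution property* if every coherent sheaf is a quotient of a vector bundle. It is *basic* if it carries a $\mathrm{GL}_n$-torsor whose total space is a quasi-affine scheme. For stacks with affine stabilizers the last two conditions are equivalent, by Totaro [To, Theorem 1.1] and Gross [Gr].

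### Previous results

**Regular rings.** Every flat affine group scheme of finite type over a regular Noetherian ring of dimension at most 2 is linear. This is due to Raynaud, Thomason [Th] and Gabber; see [SGA3, VI$_B$, 11.11.1 and §13]. Over a discrete valuation ring, Duong, Hai and dos Santos [DHS, §3] construct explicit faithful representations of Néron blowups. In higher dimension, reductive groups over normal Noetherian rings are linear [Th], [Gi]. Grothendieck's non-linear tori [SGA3, X 1.6, XI 4.6] live over a nodal curve. To my knowledge, no non-linear example over a regular ring was known.

**Smooth stacks.** Totaro asked whether every smooth stack over a field with affine diagonal has the resolution property [To, Question 2]. The question is recorded as open in [Al] and [BHM]. The known examples of stacks that are not global quotients, listed in the 2026 survey [AHL, §2.1], are singular or have non-affine diagonal.

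**Artinian rings.** Conrad asked whether every smooth affine group scheme over the dual numbers $k[\varepsilon]$ is linear [Co]. A positive answer was announced in the withdrawn preprint [BR]. In characteristic 0 a Heisenberg group is a counterexample; I recall it from the discussion of [Co] as due to A. Mathew. It gives no obstruction in characteristic $p$.

### New results

**Theorem A.** *Let $A$ be a ring and $\mathfrak p$ a prime such that $A_{\mathfrak p}$ is a regular local ring of dimension 3. There is a smooth affine $A$-group scheme $\mathcal G$ with the following properties.*

1. *Its fibres are geometrically connected of dimension 4, and its fibre over $\operatorname{Frac}A_{\mathfrak p}$ is $\mathrm{GL}_2$.*
2. *Its fibre at $\mathfrak p$ contains a subgroup $\mathbf G_a^3$ that is killed by every homomorphism $\mathcal G\to\mathrm{GL}_n$ defined over the completion $\widehat{A_{\mathfrak p}}$.*

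Thus $\mathcal G$ does not even admit a monomorphism to $\mathrm{GL}_n$. Combining this with the known positive result gives a complete answer for regular rings.

**Corollary.** *Let $A$ be a regular Noetherian ring. All flat affine $A$-group schemes of finite type are linear if and only if $\dim A\le 2$.*

**Theorem B.** *Over every field $k$ there is a smooth algebraic stack $X$ of finite type, with affine diagonal, that does not have the resolution property. It contains the scheme $\mathbf A^1\setminus\{0\}$ as a dense open substack, and every vector bundle on it is trivial. It is not a quotient of an algebraic space by $\mathrm{GL}_n$.*

**Theorem C.** *Let $X$ be a Noetherian algebraic stack on which a prime $p$ is nilpotent. If $X_{\mathrm{red}}$ is basic, then $X$ is basic.*

**Theorem D.** *Let $A$ be an Artinian local ring. All flat affine $A$-group schemes of finite type are linear if and only if $A$ is a field or has positive residue characteristic.*

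The new part of Theorem D is linearity in positive residue characteristic. Our counterexamples have positive-dimensional stabilizers, so they do not settle Totaro's Question 1, which concerns schemes and stacks with quasi-finite stabilizers.

### Method

In [DHS], a faithful representation of the Néron blowup of $G$ along $H$ is built from Chevalley's projective embedding of $G/H$. We reverse this. A representation of the blowup gives a family of lattices, and hence a map from $G/H$ to a Grassmannian. We then choose $H$, over a base of dimension 2, so that every such map is constant on one fibre. The choice was suggested by Raynaud's quotient that is not a scheme [Ra, X 13].

For Theorem C, we use a vanishing theorem of Peskine and Szpiro to find a frame bundle with no coherent $H^2$. We then kill the obstruction to lifting it with a Steinberg representation.

## 1. Néron blowups and lattices

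This section recalls two standard constructions; compare [MRR] and [BL].

Let $S$ be a Noetherian scheme, $Y$ a smooth $S$-scheme, and $Z\subset Y$ a closed subscheme, smooth over $S$, with ideal $\mathcal I$. Put
$$D(Y,Z)=\operatorname{Spec}_Y\mathcal O_Y[t,\,t^{-1}\mathcal I],$$
where the algebra is formed inside $\mathcal O_Y[t,t^{-1}]$.

**Lemma 1.**

(a) *$D(Y,Z)$ is affine over $Y\times\mathbf A^1$ and smooth over $S\times \mathbf A^1$. Over $t\neq0$ it equals $Y\times\mathbf G_m$. Over $t=0$ it is the normal bundle of $Z$ in $Y$, functorially in $(Y,Z)$.*

(b) *Let $W$ be a scheme over $S\times\mathbf A^1$ on which $t$ is a nonzerodivisor. The $W$-points of $D(Y,Z)$ are the $S$-morphisms $W\to Y$ whose restriction to $\{t=0\}$ factors through $Z$.*

*Proof.* The construction commutes with étale base change on $Y$. Étale locally, $(Y,Z)$ is $(\mathbf A^n_S,\mathbf A^d_S)$. In that case $D(Y,Z)$ is the affine space over $S\times\mathbf A^1$ with coordinates $x_1,\dots,x_d,x_{d+1}/t,\dots,x_n/t$. This gives smoothness. The defining algebra reduces modulo $t$ to $\bigoplus_j\mathcal I^j/\mathcal I^{j+1}$, and the rest of (a) is clear.

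For (b), a morphism $W\to Y$ lifts, necessarily uniquely, exactly when $\mathcal I\mathcal O_W\subset t\mathcal O_W$. ∎

If $Y$ is a group scheme and $Z$ a subgroup scheme, (b) makes $D(Y,Z)$ a group scheme over $S\times\mathbf A^1$. It is the Néron blowup of $Y\times \mathbf A^1$ along $Z\times\{0\}$.

Now let $R$ be a ring and let $C$ be $R[t]$ or $R[[t]]$. For an $R$-algebra $B$ put $C_B=C\otimes_RB$. The sequence $0\to C\xrightarrow{t}C\to R\to0$ splits over $R$. So $t$ is a nonzerodivisor in $C_B$, and $C_B/t=B$.

A *lattice over $B$* is a finitely generated projective $C_B$-submodule $\Lambda\subset C_B[1/t]^n$ such that
$$t^NC_B^n\subset\Lambda\subset t^{-N}C_B^n$$
for some $N$. Lattices pull back to lattices along $R$-algebra maps $B\to B'$, because projective $C_{B'}$-modules have no $t$-torsion.

**Lemma 2.** *The $B$-module $Q=t^{-N}C_B^n/\Lambda$ is finitely generated projective. It therefore defines a morphism*
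$$\varphi:\operatorname{Spec}B\to\operatorname{Grass}_R(t^{-N}C^n/t^NC^n).$$
*Two $R$-algebra maps $x,y:B\to B'$ satisfy $\varphi(x)=\varphi(y)$ if and only if $x^*\Lambda=y^*\Lambda$.*

*Proof.* The module $C_B[1/t]^n/\Lambda$ is the union of the submodules $t^{-j}\Lambda/\Lambda$. Their successive quotients are isomorphic to the projective $B$-module $\Lambda/t\Lambda$, so the union is $B$-projective. It surjects onto the $B$-projective module $C_B[1/t]^n/t^{-N}C_B^n$ with kernel $Q$. Hence $Q$ is projective.

Finally, $Q$ is a quotient of the finite free module $(t^{-N}C^n/t^NC^n)\otimes_RB$. This quotient commutes with base change and determines $\Lambda$. ∎

## 2. Proof of Theorem B

Fujino and Payne [FP] constructed a smooth complete toric threefold $Y$ on which every nef line bundle is trivial. This is a property of the fan, so $Y$ exists over every field $k$. Globally generated line bundles on $Y$ are then trivial, and $H^0(Y,\mathcal O)=k$. Hence every morphism from $Y$ to a projective $k$-scheme factors through a $k$-point.

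**The stack.** Let $\Delta\subset Y\times Y$ be the diagonal, and put
$$U=Y\times\mathbf A^1,\qquad T=D(Y\times Y,\Delta).$$
Regard $Y\times Y$ as a $Y$-scheme by either projection. Lemma 1(a) shows that both maps $T\to U$ are smooth. By Lemma 1(b), the composition law $((y,y'),(y',y''))\mapsto(y,y'')$, the unit and the inverse lift uniquely to $T$. So $T\rightrightarrows U$ is a smooth groupoid. It is the algebraic form of Connes's tangent groupoid [Cn, II.5].

Let $X=[U/T]$. This is a smooth irreducible algebraic stack of finite type over $k$. Its diagonal is affine, because $T\to U\times_{\mathbf A^1}U$ is affine and $U\times_{\mathbf A^1}U$ is closed in $U\times_kU$.

Over $t\ne0$, the groupoid is the equivalence relation defined by $Y\times\mathbf G_m\to\mathbf G_m$. So $X[1/t]=\mathbf G_m$. Over $t=0$, it is the tangent bundle of $Y$, with source equal to target. So the stabilizers there have dimension 3.

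**Its vector bundles.** Let $\mathcal E$ be a vector bundle of rank $n$ on $X$, and trivialize it on $X[1/t]=\operatorname{Spec}k[t^{\pm1}]$. Its pullback to $U$ becomes a locally free subsheaf $\Lambda\subset\mathcal O_U[1/t]^n$. This is a lattice over each affine open of $Y$, with a common bound $N$.

Lemma 2 gives a morphism from $Y$ to a Grassmannian, which must factor through a $k$-point. Thus $\Lambda=\mathcal O_Y\otimes_k\Lambda_0$ for a subspace
$$t^Nk[t]^n\subset\Lambda_0\subset t^{-N}k[t]^n.$$
The subspace $\Lambda_0$ is stable under $t$, because $\Lambda$ is. It is therefore a free $k[t]$-module of rank $n$.

A basis of $\Lambda_0$ is a basis of $\Lambda$. Over $t\neq 0$ its members are pulled back from $X$, so they are compatible with the descent datum on $T[1/t]$. Since $t$ is a nonzerodivisor on $T$, they are compatible with it on all of $T$. They descend and trivialize $\mathcal E$.

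Every $\mathrm{GL}_n$-torsor over $X$ is therefore $X\times\mathrm{GL}_n$, which is not an algebraic space. By [To, Theorem 1.1], $X$ does not have the resolution property. ∎

## 3. Proof of Theorem A

### 3.1. The group scheme

Fix an odd prime $\ell=2m+1$. Let $R_0=\mathbf Z[\alpha,b]$ be a polynomial ring, and put $a=\ell^2\alpha$. The factor $\ell^2$ serves only to make the construction work where $\ell$ is not invertible.

For $\lambda\in R_0$ let
$$\mathbf G^{(\lambda)}=\operatorname{Spec}R_0[s,(1+\lambda s)^{-1}],\qquad s*s'=s+s'+\lambda ss'.$$
This is a smooth affine group scheme with character $1+\lambda s$. Each of its fibres is $\mathbf G_m$ or $\mathbf G_a$. Put
$$H=\mathbf G^{(a^3)},\qquad G=\{(g,y)\in\mathrm{GL}_2\times\mathbf G^{(\ell a^3)}:\ \det g=1+\ell a^3y\}.$$
As a scheme, $G\cong\mathrm{SL}_2\times\mathbf G^{(\ell a^3)}$. So $G$ is smooth and affine, with geometrically connected fibres of dimension 4. It contains $\mathrm{SL}_2$ as the subgroup $y=0$, and it equals $\mathrm{GL}_2$ where $a$ is invertible.

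Consider the matrix
$$M=\begin{pmatrix}a\\ b\end{pmatrix}\begin{pmatrix}a^2-b& a\end{pmatrix}=\begin{pmatrix}a(a^2-b)&a^2\\ b(a^2-b)&ab\end{pmatrix}.$$
It has determinant $0$ and trace $a^3$, so $M^2=a^3M$. Hence $s\mapsto1+sM$ is a homomorphism $H\to\mathrm{GL}_2$, with determinant $z:=1+a^3s$. Set
$$\psi(s)=\frac{z^\ell-1}{\ell a^3}=s\bigl(1+\ell\alpha\cdot a^2s\cdot q(a^3s)\bigr),\qquad q(x)=\sum_{j=2}^{\ell}\binom{\ell}{j}x^{j-2}.\tag{1}$$
We obtain a homomorphism
$$i:H\to G,\qquad i(s)=\bigl(z^m(1+sM),\ \psi(s)\bigr).$$

**Lemma 3.** *The homomorphism $i$ is a closed immersion.*

*Proof.* We show that $i$ is a proper monomorphism. The upper right entry of $z^m(1+sM)$ is $z^ma^2s$. If $i(s)=1$ over any $R_0$-algebra, then $a^2s=0$, and (1) gives $s=\psi(s)=0$. So $i$ is a monomorphism.

For properness, let $O$ be a valuation ring over $R_0$ with fraction field $K$. Let $s\in H(K)$ satisfy $i(s)\in G(O)$. The determinant $z^\ell$ is a unit of $O$, so $z$ is a unit. Therefore $a^2s\in O$.

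If $\ell\alpha$ is a unit of $O$, then so is $a$, and $s\in O$. Otherwise the factor in parentheses in (1) is a unit, and again $s\in O$. Thus $s\in H(O)$, and the valuative criterion applies. ∎

Identify $H$ with its image, and define group schemes over $R_0[t]$ by
$$\mathcal G=D(G,H),\qquad\mathcal K=D(\mathrm{SL}_2,\{1\}).$$
By Lemma 1, $\mathcal G$ is smooth and affine. Each of its fibres is a fibre of $G$ or a vector bundle of rank 3 over a fibre of $H$. So its fibres are geometrically connected of dimension 4. It equals $\mathrm{GL}_2$ where $at$ is invertible.

The inclusion $\mathrm{SL}_2\subset G$ induces a homomorphism $\mathcal K\to\mathcal G$. Over $t=0$ this is the map from $\mathfrak{sl}_2$ to the fibre $\operatorname{Lie}G/\operatorname{Lie}H$ of the normal bundle at the identity. That map is an isomorphism because $\psi'(0)=1$. Hence $\mathcal K_{t=0}\cong\mathbf G_a^3$ is a closed subgroup of $\mathcal G_{t=0}$.

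### 3.2. Two lemmas on functions on $\mathrm{SL}_2$

Let $\mathrm{SL}_2$ act on its coordinate ring by $(h\cdot f)(g)=f(gh)$. Give the entries $g_{i1}$ weight $1$ and the entries $g_{i2}$ weight $-1$. Then $\operatorname{diag}(x,x^{-1})$ acts on weight $j$ by $x^j$. For a field $k$, write $k[\mathrm{SL}_2]_{\ge0}$ for the sum of the nonnegative weight spaces.

**Lemma 4.** *Suppose that $h_1,h_2,h_3\in\mathrm{SL}_2(k)$ have pairwise non-proportional first columns. Then $\bigcap_\nu h_\nu\cdot k[\mathrm{SL}_2]_{\geq0}=k$.*

*Proof.* Filter $k[\mathrm{SL}_2]$ by degree in the $g_{ij}$. This filtration is compatible with the action and with the weights. The associated graded ring is $k[g_{ij}]/(\det)$, which embeds in $k[x_1,x_2,y_1,y_2]$ by $g_{ij}\mapsto x_iy_j$. An element $h$ acts by fixing the $x_i$ and sending $y_j$ to $h_{1j}y_1+h_{2j}y_2$.

A nonzero function of degree $d$ has a nonzero leading form, homogeneous of degree $d$ in $(y_1,y_2)$. If all weights of the function are nonnegative, this form is divisible by $y_1^{\lceil d/2\rceil}$.

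So the leading form of a function in the intersection is divisible by $(h_\nu\cdot y_1)^{\lceil d/2\rceil}$ for $\nu=1,2,3$. These three linear forms are pairwise coprime. Hence $3\lceil d/2\rceil\le d$, which forces $d=0$. ∎

The associated graded ring above is a domain, so we also have $k[\mathrm{SL}_2]^\times=k^\times$.

**Lemma 5.** *Let $O$ be a discrete valuation ring with uniformizer $\pi$, fraction field $K$ and residue field $k$. Let $\sigma\in\mathrm{SL}_2(K)$ be such that $\pi\sigma$ is integral and nonzero modulo $\pi$. Let $L\subset k^2$ be the kernel of $\pi\sigma \bmod \pi$. There is $\bar h\in\mathrm{SL}_2(k)$, with first column spanning $L$, such that*
$$f,\ \sigma\cdot f\in O[\mathrm{SL}_2]\quad\Longrightarrow\quad (f\bmod\pi)\in\bar h\cdot k[\mathrm{SL}_2]_{\ge0}.$$

*Proof.* The elementary divisors of $\pi\sigma$ are $1$ and $\pi^2$. So
$$\sigma=h'\operatorname{diag}(\pi,\pi^{-1})\,h^{-1}\qquad\text{with }h,h'\in\mathrm{SL}_2(O).$$
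The first column of $\bar h=h\bmod\pi$ spans $L$. Decompose $h^{-1}\cdot f=\sum f_j$ by weights. Then $\sum\pi^jf_j=h'^{-1}\cdot(\sigma\cdot f)$ is integral. Hence $f_j\equiv0 \pmod\pi$ for $j<0$. ∎

### 3.3. Representations of $\mathcal G$

**Proposition 6.** *Let $R$ be a complete regular local ring of dimension 2, with residue field $k$, in which $\ell$ is invertible. Let $R_0\to R$ send $\alpha,b$ to a regular system of parameters, and put $C=R[[t]]$. Then every homomorphism $r:\mathcal G_C\to\mathrm{GL}_{n,C}$ is trivial on the subgroup $\mathcal K_k$ of the closed fibre.*

*Proof.* After a finite étale local extension of $R$, we may assume that $R$ contains a primitive $\ell$-th root of unity $\zeta$. The elements $0,1,\zeta$ are distinct in $k$, and $a,b$ is a regular system of parameters of $R$.

*Step 1: a map to projective space.* Over $C[1/t]$ we have $\mathcal G=G\supset\mathrm{SL}_2$. For an $R$-algebra $B$ and $g\in\mathrm{SL}_2(B)$, we thus get $r(g)\in\mathrm{GL}_n(C_B[1/t])$ and a lattice
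$$\Lambda(g)=r(g)\,C_B^n.$$
Apply Lemma 2 to the universal $g$, and compose with the Plücker embedding. This gives an $R$-morphism $\varphi:\mathrm{SL}_{2,R}\to\mathbf P^e_R$ such that $\varphi(g)=\varphi(g')$ if and only if $\Lambda(g)=\Lambda(g')$.

The ring $R[\mathrm{SL}_2]$ is factorial by Nagata's criterion: the element $g_{11}$ is prime, and inverting it gives $R[g_{11}^{\pm1},g_{12},g_{21}]$. So $\varphi^*\mathcal O(1)$ is trivial, and
$$\varphi=[f_0:\dots:f_e]$$
for functions $f_j\in R[\mathrm{SL}_2]$ that generate the unit ideal.

*Step 2: the map is constant on the closed fibre.* Let $c\in\{0,1,\zeta\}$. The ring $O=R/(b-ca)$ is a discrete valuation ring with uniformizer $a$ and residue field $k$. Let $K$ be its fraction field.

The point $s=(\zeta-1)/a^3$ of $H(K)$ has $z=\zeta$. So it has order $\ell$, and $\psi(s)=0$. Its image under $i$ is the element
$$\sigma=\zeta^m\left(1+\frac{\zeta-1}{a}\begin{pmatrix}1\\ c\end{pmatrix}\begin{pmatrix}a-c&1\end{pmatrix}\right)\in\mathrm{SL}_2(K).$$
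The matrix $a\sigma$ is integral. Modulo $a$ it is a nonzero multiple of $\binom1c\begin{pmatrix}-c&1\end{pmatrix}$, whose kernel is spanned by $\binom1c$.

Let $B$ be a $K$-algebra. Since $\sigma\in H(C_B)$, Lemma 1(b) shows that $\sigma\in\mathcal G(C_B)$. So $r(\sigma)\in\mathrm{GL}_n(C_B)$, and
$$\Lambda(g\sigma)=\Lambda(g)\qquad\text{for all }g\in\mathrm{SL}_2(B).$$
It follows that there is a unit $u$ of $K[\mathrm{SL}_2]$ with $\sigma\cdot f_j=uf_j$ for all $j$. This unit lies in $K^\times$. Since $\sigma^\ell=1$, we have $u^\ell=1$, so $u\in O^\times$.

Lemma 5 now applies to each $f_j$. Its image in $k[\mathrm{SL}_2]$ lies in $\bar h_c\cdot k[\mathrm{SL}_2]_{\ge0}$, where the first column of $\bar h_c$ is proportional to $\binom1c$. This image does not depend on $c$. By Lemma 4 it is a constant. Hence $\varphi$ is constant on $\mathrm{SL}_{2,k}$.

*Step 3: conclusion.* Take $B=k[\mathrm{SL}_2]$, so that $C_B=k[[t]][\mathrm{SL}_2]$. Let $g\in\mathrm{SL}_2(B)$ be the universal element. Step 2 gives $\Lambda(g)=\Lambda(1)=C_B^n$, so $r(g)\in\mathrm{GL}_n(C_B)$. In other words, the restriction of $r$ to $\mathrm{SL}_{2,k((t))}$ extends to a morphism
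$$r':\mathrm{SL}_{2,k[[t]]}\to\mathrm{GL}_{n,k[[t]]},\qquad r'(1)=1.$$
Over $k[[t]]$, the two composites
$$\mathcal K\to\mathcal G\xrightarrow{\,r\,}\mathrm{GL}_n\qquad\text{and}\qquad\mathcal K\to\mathrm{SL}_2\xrightarrow{\,r'\,}\mathrm{GL}_n$$
agree after inverting $t$. They therefore agree, because $\mathcal K$ is flat. Modulo $t$, the map $\mathcal K\to\mathrm{SL}_2$ is trivial. So $r$ is trivial on $\mathcal K_k$. ∎

*Proof of Theorem A.* Let $\widehat A$ be the completion of $A_{\mathfrak p}$, and $k$ its residue field. Choose an odd prime $\ell$ that is invertible in $k$. Choose $\alpha,b,t\in A$ forming a system of parameters of $\widehat A$. If $\widehat A$ has mixed characteristic $(0,p)$, take $\alpha=p$. Pull $\mathcal G$ back along $R_0[t]\to A$. Property (1) was shown in §3.1.

By Cohen's structure theorem, $\widehat A$ is finite over a subring $C=R[[t]]$ with the same residue field. Here $R=k[[\alpha,b]]$ in equal characteristic. In mixed characteristic, $R=W[[b]]$ for a Cohen ring $W$ of $k$. By the Auslander–Buchsbaum formula, $\widehat A$ is free over $C$.

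Let $V$ be a representation of $\mathcal G_{\widehat A}$ on a finite free module. Restriction of scalars makes $V$ a representation of $\mathcal G_C$ on a finite free $C$-module. By Proposition 6, $\mathcal K_k\cong\mathbf G_a^3$ acts trivially on $V/(\alpha,b,t)V$. It therefore acts trivially on the quotient $V\otimes_{\widehat A}k$. This is property (2). ∎

**Remark.** For $A=k[\alpha,b,t]$, the stack $B\mathcal G$ is smooth over $k$, has affine diagonal, and is not basic. It is a second counterexample to Totaro's question.

## 4. Proof of Theorem C

We may assume that $X$ is nonempty. Put $X_0=X_{\mathrm{red}}$, a basic stack over $\mathbf F_p$. Its diagonal is affine. So quasi-coherent cohomology on $X_0$ is computed by the Čech complex of a smooth affine cover, and it commutes with filtered colimits.

### 4.1. Representation theory

For a reductive group $\Gamma$ over $\mathbf F_p$ we use the following facts.

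**(R1)** Every $\Gamma$-module is the union of its finite-dimensional submodules, and embeds in an injective module. The injective modules are the direct summands of direct sums of copies of $\mathbf F_p[\Gamma]$. See [Ja, I.2.13, I.3.9–3.10].

**(R2)** If $\Gamma$ is a closed subgroup of a reductive group $\Gamma'$, then $\Gamma'/\Gamma$ is affine, and injective $\Gamma'$-modules are injective over $\Gamma$. See [CPS] and [Ja, I.4.12, I.5.13].

Let $n\geq 2$, and let $\rho$ be the half-sum of the positive roots of $\mathrm{SL}_n$. Let $\mathrm{St}_r$ be the Weyl module of $\mathrm{SL}_{n,\mathbf Z}$ with highest weight $\lambda=(p^r-1)\rho$. It is a finite free $\mathbf Z$-module. The next lemma is a standard argument going back to [CPSK].

**Lemma 7.** *Let $N$ be a finite-dimensional module for $\mathrm{SL}_{n,\mathbf F_p}$. Then $H^1(\mathrm{SL}_{n,\mathbf F_p},\,N\otimes\operatorname{End}\mathrm{St}_r)=0$ for all large $r$.*

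*Proof.* Modulo $p$, $\mathrm{St}_r$ is the Steinberg module. It is both the Weyl module $V(\lambda)$ and the induced module $H^0(\lambda)$ [Ja, II.3.18–3.19]. So the group in question is $\operatorname{Ext}^1(V(\lambda),N\otimes H^0(\lambda))$.

For large $r$, the weight $\lambda+\mu$ is dominant for every weight $\mu$ of $N$. By the tensor identity and Kempf's vanishing theorem [Ja, II.4.5], $N\otimes H^0(\lambda)$ then has a filtration with quotients $H^0(\lambda+\mu)$. Finally, $\operatorname{Ext}^1(V(\lambda),H^0(\nu))=0$ for all dominant $\nu$ [Ja, II.4.13]. ∎

### 4.2. A torsor with no second cohomology

For a $\Gamma$-torsor $P\to X_0$ and a $\Gamma$-module $J$, write $J_P$ for the associated quasi-coherent sheaf on $X_0$. Call $P$ *good* if $P$ is a quasi-affine scheme and
$$H^2(X_0,\mathcal F\otimes J_P)=0$$
for every quasi-coherent $\mathcal F$ and every injective $\Gamma$-module $J$.

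**Lemma 8.** *Let $\Gamma\subset\Gamma'$ be a closed embedding of reductive groups. If $P$ is a good $\Gamma$-torsor, then $P'=P\times^\Gamma\Gamma'$ is a good $\Gamma'$-torsor.*

*Proof.* The vanishing condition follows from (R2). The map $P'\to\Gamma\backslash\Gamma'$ becomes $P\times\Gamma'\to\Gamma'$ after a faithfully flat base change, so it is quasi-affine. Its target is affine by (R2). ∎

**Proposition 9.** *The stack $X_0$ carries a good $\mathrm{SL}_n$-torsor for some $n\ge 2$.*

*Proof.* Let $Y\to X_0$ be a $\mathrm{GL}_e$-torsor with $Y$ quasi-affine. We begin as in [To, §3]. The scheme $Y$ is an invariant quasi-compact open subset of $\operatorname{Spec}\mathcal O(Y)$. The radical ideal of its complement is a $\mathrm{GL}_e$-submodule of $\mathcal O(Y)$, since $\mathrm{GL}_e$ is smooth. By (R1) and quasi-compactness, some finite-dimensional submodule $F$ of this ideal has the same zero locus.

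Put $E=(F\oplus F)^*$ and $d=\dim E\ge2$. Evaluation gives an equivariant *affine* morphism
$$f:Y\to E\setminus\{0\}.$$
Let $\Omega\subset\operatorname{Hom}(E,\mathbf A^{d-1})$ be the open subscheme of surjective linear maps, and put
$$P=\{(y,u)\in Y\times\Omega:\ u(f(y))=0\}.$$
This is the frame bundle of the equivariant vector bundle $(E\otimes\mathcal O_Y)/\mathcal O_Yf$. Hence $P$ is quasi-affine, and it is a torsor over $X_0$ under $\Gamma=\mathrm{GL}_e\times\mathrm{GL}_{d-1}$.

The projection $P\to\Omega$ factors as
$$P\longrightarrow\{(v,u)\in(E\setminus\{0\})\times\Omega:\ u(v)=0\}\longrightarrow\Omega.$$
The first map is a base change of $f$. The second is the $\mathbf G_m$-torsor of the line bundle $\ker u$. So $P\to\Omega$ is affine.

We claim that $H^2$ of every quasi-coherent sheaf on $\Omega$ vanishes. The argument is that of Peskine and Szpiro [PS, III.4.1]. Write $\Omega=\operatorname{Spec}S\setminus V(I)$, where $S$ is a polynomial ring over $\mathbf F_p$ and $I$ is the ideal of maximal minors of the generic $(d-1)\times d$ matrix. The Hilbert–Burch resolution
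$$0\to S^{d-1}\to S^d\to S\to S/I\to0$$
has length 2. Frobenius is flat on $S$, so $S/I^{[p^j]}$ also has a free resolution of length 2. The Frobenius powers $I^{[p^j]}$ are cofinal with the ordinary powers of $I$. Hence, for every $S$-module $Q$,
$$H^2(\Omega,\widetilde Q)=H^3_I(Q)=\varinjlim_j\operatorname{Ext}^3_S(S/I^{[p^j]},Q)=0.$$
Every quasi-coherent sheaf on $\Omega$ is the restriction of some $\widetilde Q$, so the claim follows.

The same vanishing holds on $P$, since $P\to\Omega$ is affine. The map $P\to X_0$ is affine too, so
$$H^2(X_0,\mathcal F\otimes\mathbf F_p[\Gamma]_P)=H^2(P,\mathcal F|_P)=0.$$
By (R1), $P$ is good. Now embed $\Gamma$ in some $\mathrm{SL}_n$ and apply Lemma 8. ∎

### 4.3. Killing the obstruction

Let $\mathcal N$ be the nilradical of $\mathcal O_X$, and let $X_j\subset X$ be defined by $\mathcal N^{j+1}$. The ideal $\mathcal I=\mathcal N^{j+1}/\mathcal N^{j+2}$ of $X_j$ in $X_{j+1}$ is an $\mathcal O_{X_0}$-module.

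We recall the usual obstruction class. Let $\Gamma$ be a smooth affine group scheme over $\mathbf Z$. Let $P_j$ be a $\Gamma$-torsor on $X_j$, with restriction $P$ to $X_0$. Choose a smooth affine cover of $X_{j+1}$ whose restriction to $X_j$ trivializes $P_j$. The terms of its Čech nerve are affine, being nilpotent thickenings of affine schemes. By smoothness of $\Gamma$, the gluing cocycle of $P_j$ lifts to a cochain over $X_{j+1}$. Its coboundary defines a class
$$o(P_j)\in H^2\bigl(X_0,\mathcal I\otimes(\operatorname{Lie}\Gamma)_P\bigr).$$
This class vanishes if and only if $P_j$ lifts to $X_{j+1}$. For a homomorphism $\theta:\Gamma\to\Gamma'$, the construction gives $o(\theta_*P_j)=d\theta\,(o(P_j))$.

**Proposition 10.** *Suppose that $X_j$ carries an $\mathrm{SL}_n$-torsor $P_j$, with $n\geq 2$, whose restriction $P$ to $X_0$ is good. Then $X_{j+1}$ carries an $\mathrm{SL}_{n'}$-torsor with good restriction, for some $n'\geq 2$.*

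*Proof.* Over $\mathbf F_p$, embed $\mathfrak{sl}_n$ in an injective $\mathrm{SL}_n$-module $J$. Since $P$ is good, $o(P_j)$ maps to zero in $H^2(X_0,\mathcal I\otimes J_P)$. Cohomology commutes with filtered colimits. So $o(P_j)$ already maps to zero in $H^2(X_0,\mathcal I\otimes N_P)$ for some finite-dimensional submodule $N$ with $\mathfrak{sl}_n\subset N\subset J$.

Let $V=\mathbf Z\oplus\mathbf Z^n$ be the sum of the trivial and standard representations. Consider the homomorphism over $\mathbf Z$
$$\theta:\mathrm{SL}_n\to\mathrm{GL}(V\otimes\mathrm{St}_r).$$
Modulo $p$, its differential is a map of $\mathrm{SL}_n$-modules $\mathfrak{sl}_n\to\operatorname{End}(V\otimes\mathrm{St}_r)\otimes\mathbf F_p$. The obstruction to extending this map to $N$ lies in
$$H^1\bigl(\mathrm{SL}_{n,\mathbf F_p},\ (N/\mathfrak{sl}_n)^*\otimes\operatorname{End}V\otimes\operatorname{End}\mathrm{St}_r\bigr).$$
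By Lemma 7 we can choose $r$ so that this group is zero. Then $d\theta$ factors through $N$, so $o(\theta_*P_j)=0$. Hence $\theta_*P_j$ lifts to $X_{j+1}$.

Extend the structure group of the lift along a closed embedding $\mathrm{GL}(V\otimes\mathrm{St}_r)\subset\mathrm{SL}_{n'}$. The homomorphism $\theta$ has trivial kernel, because an element acting trivially on both $\mathrm{St}_r$ and $\mathbf Z^n\otimes\mathrm{St}_r$ acts trivially on $\mathbf Z^n$. So the composite $\mathrm{SL}_n\to\mathrm{SL}_{n'}$ is a closed embedding over $\mathbf F_p$. By Lemma 8, the new torsor has good restriction to $X_0$. ∎

*Proof of Theorem C.* We have $X=X_j$ for large $j$. Propositions 9 and 10 therefore give an $\mathrm{SL}_n$-torsor $\mathcal P\to X$ whose restriction $P$ to $X_0$ is quasi-affine.

Cover $P$ by affine opens $\{h_\nu\ne0\}$, with $h_\nu\in\mathcal O(P)$. The corresponding opens of $\mathcal P$ are nilpotent thickenings of affine schemes, hence affine schemes.

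Since $p\in\mathcal N$, a congruence $u\equiv v\pmod{\mathcal N}$ implies $u^{p^e}\equiv v^{p^e}\pmod{\mathcal N^{e+1}}$. For large $e$, the $p^e$-th powers of local lifts of $h_\nu$ thus glue to a function on $\mathcal P$. So $\mathcal P$ is covered by affine non-vanishing loci of global functions, which means that it is quasi-affine.

The associated $\mathrm{GL}_n$-torsor has total space isomorphic to $\mathcal P\times\mathbf G_m$. Hence $X$ is basic. ∎

## 5. Proof of Theorem D

The case of a field is classical.

**Residue characteristic $p$.** Let $k$ be the residue field of $A$, and let $G$ be a flat affine $A$-group scheme of finite type. Then $BG$ is a Noetherian algebraic stack on which $p$ is nilpotent, and its reduction is $BG_k$. There is an embedding $G_k\subset\mathrm{GL}_{e,k}$ with quasi-affine quotient [To, Lemma 3.1], so $BG_k$ is basic.

By Theorem C, $BG$ carries a $\mathrm{GL}_n$-torsor $\mathcal P$ that is a quasi-affine scheme. Its pullback along $\operatorname{Spec}A\to BG$ is trivial, since $A$ is local. So $\mathcal P=[\mathrm{GL}_{n,A}/G]$ for a homomorphism $G\to\mathrm{GL}_{n,A}$.

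This homomorphism is the base change of the tautological section $\operatorname{Spec}A\to\mathcal P$ along $\mathrm{GL}_{n,A}\to\mathcal P$. The section is a closed immersion, because $\mathcal P$ is a separated scheme. Hence $G$ is linear.

**Residue characteristic 0.** We include the known Heisenberg example for completeness. If $A$ is not a field, choose $\varepsilon\ne0$ in $A$ with $\varepsilon^2=0$. Give $\mathbf G_m\times\mathbf A^2$ the group law
$$(u,x,y)(u',x',y')=\bigl(uu'(1+\varepsilon xy'),\ x+x',\ y+y'\bigr).$$
The subgroup $\mathbf G_m$ is central, and the commutator of $(1,1,0)$ and $(1,0,1)$ is $(1+\varepsilon,0,0)$.

In a representation on a finite free module, the summand of $\mathbf G_m$-weight $j$ is a subrepresentation, free of some rank $d_j$. A commutator has determinant 1 on it. So
$$1=(1+\varepsilon)^{jd_j}=1+jd_j\varepsilon.$$
Since $A$ contains $\mathbf Q$, this forces $jd_j=0$. Thus $\mathbf G_m$ acts trivially in every such representation, and the group is not linear. ∎

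This example also shows that Theorem C fails in characteristic 0. When the residue characteristic at $\mathfrak p$ is positive, Theorems A and D together show that $\mathcal G$ is linear over every Artinian quotient of $A_{\mathfrak p}$, but not over $\widehat{A_{\mathfrak p}}$.

## References

[Al] J. Alper, *Artin algebraization and quotient stacks*, arXiv:1510.07804.

[AHL] J. Alper, D. Halpern-Leistner, *The intrinsic approach to moduli theory*, arXiv:2603.21412.

[BHM] D. Bragg, J. Hall, S. Mathur, *Unipotent morphisms*, arXiv:2110.15041.

[BL] A. Beauville, Y. Laszlo, *Conformal blocks and generalized theta functions*, Comm. Math. Phys. 164 (1994), 385–419.

[BR] G. Battiston, M. Romagny, *Representations of affine group schemes over general rings*, arXiv:1807.01009 (withdrawn).

[Cn] A. Connes, *Noncommutative Geometry*, Academic Press, 1994.

[Co] B. Conrad, *Smooth linear algebraic groups over the dual numbers*, MathOverflow question, 2010.

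[CPS] E. Cline, B. Parshall, L. Scott, *Induced modules and affine quotients*, Math. Ann. 230 (1977), 1–14.

[CPSK] E. Cline, B. Parshall, L. Scott, W. van der Kallen, *Rational and generic cohomology*, Invent. Math. 39 (1977), 143–163.

[DHS] N. D. Duong, P. H. Hai, J. P. dos Santos, *On the structure of affine flat group schemes over discrete valuation rings*, arXiv:1701.06518.

[FP] O. Fujino, S. Payne, *Smooth complete toric threefolds with no nontrivial nef line bundles*, Proc. Japan Acad. Ser. A 81 (2005), 174–179.

[Gi] P. Gille, *When is a reductive group scheme linear?*, arXiv:2103.07305.

[Gr] P. Gross, *Tensor generators on schemes and stacks*, Algebr. Geom. 4 (2017), 501–522.

[Ja] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.

[MRR] A. Mayeux, T. Richarz, M. Romagny, *Néron blowups and low-degree cohomological applications*, arXiv:2001.03597.

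[PS] C. Peskine, L. Szpiro, *Dimension projective finie et cohomologie locale*, Publ. Math. IHÉS 42 (1973), 47–119.

[Ra] M. Raynaud, *Faisceaux amples sur les schémas en groupes et les espaces homogènes*, Lecture Notes in Math. 119, Springer, 1970.

[SGA3] M. Demazure, A. Grothendieck et al., *Schémas en groupes*, Lecture Notes in Math. 151–153; revised edition of Tome I, Soc. Math. France, 2011.

[Th] R. W. Thomason, *Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes*, Adv. Math. 65 (1987), 16–34.

[To] B. Totaro, *The resolution property for schemes and stacks*, J. Reine Angew. Math. 577 (2004), 1–22.
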